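\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\ii}{\mathbf i}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\CLE}{\mathrm{CLE}_4}
\newcommand{\gd}{\gamma^{\downarrow}}
\newcommand{\gu}{\gamma^{\uparrow}}

\begin{document}
\title{Conformal Loop Ensembles in Bounded Lecture-Hall Tableaux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two independent bounded lecture hall tableaux, viewed as dimer covers, superimpose to a family of disjoint loops. For an arbitrary limiting bottom boundary and arbitrary positive weights, we show that the scaling limit of these loops is the nested conformal loop ensemble $\CLE$ in the spectral coordinate of the liquid region. The homotopy type of the loops relative to any finite set of points converges in total variation. The regions enclosed by the loops converge in measure, jointly with the difference of the two height functions, to the level-line coupling of $\CLE$ with the Gaussian free field. We prove the corresponding statements for uniformly random lozenge tilings of a hexagon. To our knowledge, these are the first models with frozen regions in which the double-dimer limit is identified. Convergence of the loops as curves is not claimed.
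\end{abstract}
\maketitle

\section{Introduction}

Kenyon and Okounkov \cite{KO} predicted that the height function of a planar dimer model fluctuates like the Gaussian free field (GFF), in a conformal structure determined by the limit shape. There is a finer, geometric form of conformal invariance. The union of two independent dimer covers consists of doubled edges and disjoint loops, and the loops are the contour lines of the difference of the two height functions. Kenyon conjectured that they converge to $\CLE$; see \cite{Ken14}. This does not follow from convergence to the GFF, because contour lines do not depend continuously on a random distribution.

Li, Keating and Prause \cite{LKP} found the limit shape of bounded lecture hall tableaux and, for bottom boundaries with an interval structure, their GFF fluctuations. Here we identify the limit of the loops. We do so for every bottom boundary profile, and also for lozenge tilings of a hexagon.

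\subsection*{The model and its loops}

Let $\lambda$ be a partition with at most $n$ parts, and let $\mathsf x_0,\dots,\mathsf x_{t-1}$ be positive weights with sum $1$. A \emph{bounded lecture hall tableau} fills $\lambda$ with nonnegative integers $L(i,j)$. The ratios $L(i,j)/(n+j-i)$ must be less than $t$, weakly decreasing along rows, and strictly decreasing down columns. A cell whose ratio has integer part $k$ has weight $\mathsf x_k$. We sample a tableau with probability proportional to the product of these weights.

The lecture hall graph has vertices $(i,k+\frac r{i+1})$ with $0\le k<t$ and $0\le r\le i$. From this vertex, an edge of weight $1$ leads to the next lower vertex of the same column, and an edge of weight $\mathsf x_k$ leads to $(i+1,k+\frac r{i+2})$. Put $\ell_j=\lambda_j+n-j$. By \cite{CK}, tableaux correspond to $n$ non-intersecting paths from the tops of columns $0,\dots,n-1$ to the points $(\ell_j,0)$.

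Split each vertex into an entrance and an exit, joined by a short edge. Attach a pendant vertex to the entrance of each source and to the exit of each sink. Path systems are then the dimer covers of a planar bipartite graph \cite{CKN}. We write $\Gamma_n$ for the set of loops formed by two independent samples.

For small $\epsilon>0$, every path crosses the line $y=\kappa-\epsilon$ exactly once, along a vertical edge. We draw the model in the coordinates $(\chi,s)$, where $\chi=x/n$ and $s$ is the piecewise affine function of $y$ with value
\[
s_\kappa=\mathsf x_\kappa+\dots+\mathsf x_{t-1}\qquad\text{at }y=\kappa-\epsilon,\quad 0\le\kappa\le t .
\]
Thus paths run from $s=0$ to $s=1$. The points $((x-\frac12)/n,s_\kappa)$ with $x\in\mathbb Z$ are called \emph{marked points}.

\subsection*{Previous work and obstacles}

GFF fluctuations in the presence of frozen regions are now known in wide generality; see \cite{Pet,Dui,BGG,Hua} for lozenge tilings and \cite{LKP,Rap} for tableaux. The results on loops that we know of concern the square lattice with Temperleyan boundary conditions, where the limit shape is flat.

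In that setting, Kenyon \cite{Ken14} expressed topological observables of the loops as determinants twisted by $SL_2$ connections, and proved their conformal invariance. Dub\'edat \cite{Dub} considered unipotent local monodromies. He identified the limit with an isomonodromic tau function, and with the corresponding observable of $\CLE$. Basok and Chelkak \cite{BC} showed that these observables determine the probabilities of homotopy classes. A crossing estimate of Bai and Wan \cite{BW} completed the identification with $\CLE$, and Basok and Izyurov \cite{BI} studied the nesting field. We use the continuum results of \cite{Dub,BC,BW} as stated in Theorem~\ref{thm:known}.

Their lattice analysis rests on discrete complex analysis and does not apply here. The lecture hall graph is not periodic, and its inverse Kasteleyn matrix varies exponentially and oscillates. Moreover, the connection jumps across cuts that must pass through the frozen boundary, which can be very irregular for a general profile.

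\subsection*{Main results and method}

Let $\zeta:\LL\to\HH$ be the spectral coordinate of the liquid region (Lemma~\ref{lem:zeta}). Let $\Gamma$ be the preimage under $\zeta$ of the nested $\CLE$ in $\HH$ \cite{SW}.

\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item \emph{Topology of the loops.} Puncture the liquid region at finitely many points, and keep the loops that surround at least two of them. Theorem~\ref{thm:lam} shows that the isotopy class of this collection converges in total variation to that obtained from $\Gamma$. We assume only that the bottom boundary has bounded support and converges weakly. The bound $t$ and the weights are unrestricted.

\item \emph{Enclosed regions and level lines.} Suppose that $\max_k\mathsf x_k\to0$. Theorem~\ref{thm:regions} couples $\Gamma_n$ with $\Gamma$ so that the regions enclosed by their loops satisfy
\[
\EE\sum_j|D^n_j\,\triangle\,D_j|^2\longrightarrow0 .
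\]
In the same coupling, the difference of the two height functions converges to the GFF whose level lines are $\Gamma$.

\item \emph{Lozenge tilings.} Theorem~\ref{thm:hex} gives (i) and (ii) for the hexagon. There the punctures in (i) are required to have distinct limiting levels.
\end{enumerate}

We do not prove tightness of the loops as curves, so thin fingers of vanishing area are not excluded.

The proof has three steps. First, the loop observables depend only on transfer matrices between levels, so the graph can be replaced exactly by Poisson paths. Second, because the connection is unipotent, all terms coupling a cut to itself vanish. What remains is a Fredholm determinant whose kernel involves only macroscopically separated points. Third, we route all cuts to the part of the frozen boundary near $s=0$, which is regular for every profile. Expanding the determinant along cuts goes back to \cite{Ken14}. The Poisson kernel is of the type found in \cite{GR}, and our contour analysis follows the tradition of \cite{Pet,DM,BBFM}.

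\medskip
\noindent\textbf{Organization of the paper.} Section~\ref{sec:det} derives the Fredholm determinant, and Section~\ref{sec:ker} computes its limit. Section~\ref{sec:cle} deduces (i) and (ii). Appendix~\ref{app:tau} identifies the limiting determinant as a tau function, and Appendix~\ref{app:hex} treats the hexagon.

\section{Laminations and Twisted Determinants}\label{sec:det}

In this section we write the generating function of the loops as a Fredholm determinant. The result is Proposition~\ref{prop:fred}.

\begin{assumption}\label{ass}
There is a constant $\beta$ with $\ell_1\le\beta n$. The measures $\frac1n\sum_j\delta_{\ell_j/n}$ converge weakly to a measure $\mathbf m$, which is not Lebesgue measure on $[0,1]$.
\end{assumption}

The bound $t$ and the weights may depend on $n$ in any way. The measure $\mathbf m$ has density at most $1$, so $\sigma_0:=\int a\,\mathbf m(da)-\frac12>0$. Write $\mathrm{St}(z)=\int(z-a)^{-1}\mathbf m(da)$, and set
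\begin{align*}
V_s(z)&=z\bigl(1-(1-s)e^{-\mathrm{St}(z)}\bigr),\\
S(z)&=z\log(1-s)+\int_0^\chi\log(z-a)\,da-\int\log(z-a)\,\mathbf m(da).
\end{align*}
For $\chi\geq0$ these are related by
\begin{equation}\label{eq:SV}
e^{S'(z)}=\frac{z-V_s(z)}{z-\chi}.
\end{equation}
The \emph{liquid region} $\LL$ is the set of $(\chi,s)\in\RR\times(0,1)$ for which $V_s(z)=\chi$ has a root in $\HH$. For boundaries with an interval structure, the next lemma is in \cite{LKP}. The Cauchy--Schwarz argument is Biane's \cite{Bia}.

\begin{lemma}\label{lem:zeta}
There is a positive measure $\sigma$ on $[0,\beta]$, of mass $\sigma_0$, such that
\begin{equation}\label{eq:V}
V_s(z)=sz+(1-s)\Bigl(1+\int\frac{\sigma(da)}{z-a}\Bigr).
\end{equation}
For $(\chi,s)\in\LL$ the root $\zeta\in\HH$ is unique and is a simple zero of $S'$, and $0<\chi\le\beta$. The map $\zeta:\LL\to\HH$ is a diffeomorphism. It sends level $s$ onto the set where $\mathfrak q(z):=\int|z-a|^{-2}\sigma(da)$ equals $s/(1-s)$.
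\end{lemma}

\begin{proof}
For $z\in\HH$, the argument of $ze^{-\mathrm{St}(z)}$ is
\[
\int\bigl(\mathbf 1_{a<0}+\mathbf m'(a)\bigr)\frac{\Im z}{|z-a|^2}\,da\in(0,\pi).
\]
This function is real on $\RR\setminus[0,\beta]$ and equals $z-1-\sigma_0/z+O(z^{-2})$ at infinity. Its Nevanlinna representation gives \eqref{eq:V}. Hence $\Im V_s=\Im z\,(s-(1-s)\mathfrak q)$, and each $z\in\HH$ is a root for exactly one pair $(\chi,s)$, which depends smoothly on $z$.

Let $z\in\HH$ be a root. Suppose that $z'\in\HH\cup(\beta,\infty)$ is another root with $\mathfrak q(z')\le s/(1-s)$, or that $z'=z$ is a double root. Then
\[
\int\frac{\sigma(da)}{(z-a)(z'-a)}=\frac s{1-s}=\mathfrak q(z).
\]
Equality in the Cauchy--Schwarz inequality forces $z'=\bar z$, which is impossible. So the root is unique and simple, and the implicit function theorem applies.

Finally, $(\zeta-\chi)/\zeta=(1-s)e^{-\mathrm{St}(\zeta)}$. The argument of the right side is positive and at most the angle that $[0,\beta]$ subtends at $\zeta$. Thus $0<\chi\le\beta$. Since $|\Im S'|<\pi$, \eqref{eq:SV} shows that $\zeta$ is a simple zero of $S'$.
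\end{proof}

For small $s$ there is a unique $\zeta_*=\zeta_*(s)>\beta$ with $\mathfrak q(\zeta_*)=s/(1-s)$. Put $\chi_*=V_s(\zeta_*)$. Then $\zeta_*\to\infty$ and $\chi_*\to1$ as $s\to0$, and
\begin{equation}\label{eq:edge}
V_s(z)-\chi_*=(1-s)(z-\zeta_*)^2\int\frac{\sigma(da)}{(z-a)(\zeta_*-a)^2}.
\end{equation}
So $(\chi,s)\in\LL$ for $\chi$ slightly below $\chi_*$, and $\zeta\to\zeta_*$ as $\chi\uparrow\chi_*$. For $\chi\geq\chi_*$ there is a real root $z'\geq\zeta_*$, so $(\chi,s)\notin\LL$ by the proof above.

\begin{definition}
Let $p_1,\dots,p_m$ be distinct points. The \emph{lamination} of a loop ensemble is the isotopy class, in the complement of these points, of the collection of loops that surround at least two of them.
\end{definition}

Fix distinct $p_1,\dots,p_m\in\LL$ and marked points $p_k^n\to p_k$. We work in the rectangle $[-1,\beta+1]\times[0,1]$. Since $\LL$ is a disc containing the punctures, laminations of the rectangle correspond to laminations of $\LL$, and through $\zeta$ to laminations of $\HH$. For large $n$, a small isotopy identifies the punctures $p_k^n$ and $p_k$.

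Choose disjoint simple arcs $c_k$, called \emph{cuts}, made of horizontal and vertical segments. The cut $c_k$ starts at $p_k$ and stays in $\LL$ until it joins a level $s^{(k)}$ just left of $\chi_*(s^{(k)})$. It then follows that level to the right side of the rectangle. We take the $s^{(k)}$ small enough for Lemma~\ref{lem:edge} below, and such that any two of the numbers $\zeta_*(s^{(k)})$ differ by a factor of at least $e^{10}$. For finite $n$ we move the cuts by $o(1)$, so that they start at $p_k^n$ and their vertical segments lie on lines $n\chi\in\mathbb Z+\frac12$.

Let $N=(N_1,\dots,N_m)$ be nilpotent $2\times2$ matrices. The \emph{holonomy} $\mathrm{hol}(\gamma)$ of a path is the product, from left to right, of one factor $1\pm N_k$ for each crossing of $c_k$. The sign is that of $d\chi\wedge ds(\dot c_k,\dot\gamma)$. Holonomy is invariant under homotopy, and every $SL_2$ representation of the fundamental group with unipotent local monodromies arises in this way. Define
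\[
\tau_n(N)=\EE\prod_{\gamma\in\Gamma_n}\tfrac12\tr\mathrm{hol}(\gamma).
\]
A loop surrounding at most one puncture contributes $1$, so the product depends only on the lamination.

\begin{lemma}\label{lem:LGV}
Let $M_{ij}$ be the total weight of paths from source $i$ to sink $j$. Let $M^N_{ij}$ be the $2\times2$ matrix obtained by weighting each path also by its holonomy. Then $\tau_n(N)=\det M^N/(\det M)^2$.

This ratio is unchanged if the paths are replaced by Poisson paths. These are nondecreasing paths $[0,1]\to\mathbb Z$ with unit jumps, weighted by Lebesgue measure on their jump times.
\end{lemma}

\begin{proof}
Form the weighted adjacency matrix between exits and entrances, with a minus sign on the short edges. Eliminating the non-pendant vertices shows that its determinant is $\pm\det M$. By the Lindstr\"om--Gessel--Viennot lemma all dimer covers enter with the same sign, so this is a Kasteleyn matrix.

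Now multiply each entry by the holonomy of its edge. By Kenyon's theorem \cite{Ken14}, the resulting determinant is the sum, over pairs of dimer covers, of their weight times $\prod_\gamma\frac12\tr\mathrm{hol}(\gamma)$. The same elimination turns this determinant into $\det M^N$.

For the second claim, a path that crosses layer $k$ from column $x$ to column $x'$ is a weakly decreasing sequence of $x'-x$ indices in $\{0,\dots,x\}$. These paths have total weight $\binom{x'}x\mathsf x_k^{x'-x}$. By the binomial theorem, the weight between marked levels $s<s'$ is $\binom{x'}x(s'-s)^{x'-x}$. This is $x'!/x!$ times the Poisson weight
\[
\frac{(s'-s)^{x'-x}}{(x'-x)!}.
\]
The homotopy class of a path is determined by its endpoints and its positions at the levels of the punctures. Therefore $M$ and $M^N$ change by the same row and column factors.
\end{proof}

From now on we use Poisson paths. A \emph{crossing} $e$ of a cut is of one of two kinds.
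\begin{itemize}
\item It is a site $(x,s)$ on a horizontal segment. Then $e^-=e^+=(x,s)$.
\item It is a jump from $e^-=(x-1,s)$ to $e^+=(x,s)$ across a vertical segment.
\end{itemize}
Let $\mu$ be the signed measure on crossings given by $dx$ (signed counting measure) on horizontal segments and by $-ds$ on vertical ones.

For $p=(x,s)$ and $q=(x',s')$, let $W(p,q)$ be the weight of paths from $p$ to $q$ if $s'>s$, and $0$ otherwise. Let $\Phi(i,q)$ be the weight from source $i$ to $q$, and $\Psi(p,j)$ the weight from $p$ to sink $j$. Set
\[
K=\Psi M^{-1}\Phi-W,\qquad K(e,e')=K(e^+,e'^-).
\]
Call $\mathbf k=(k_1,\dots,k_r)$ \emph{reduced} if $r\geq2$ and $k_j\ne k_{j+1}$ for all $j$, cyclically. For such $\mathbf k$ put
\[
T_n(\mathbf k)=\int_{c_{k_1}\times\dots\times c_{k_r}}\prod_{j=1}^rK(e_j,e_{j+1})\,\mu(de_j),\qquad e_{r+1}=e_1 .
\]

\begin{proposition}\label{prop:fred}
Let $\mathcal K_n$ have kernel $K(e,e')N_l\,\mu(de')$ for $e\in c_k$ and $e'\in c_l$ with $k\ne l$, and kernel zero for $k=l$. Then $\tau_n(N)=\det_2(1+\mathcal K_n)$, where $\det_2$ is the regularized determinant of a Hilbert--Schmidt operator. For small $N$,
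\begin{equation}\label{eq:series}
\log\tau_n(N)=\sum_{\mathbf k\ \mathrm{reduced}}\frac{(-1)^{r-1}}r\tr(N_{k_1}\cdots N_{k_r})\,T_n(\mathbf k).
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathbf N$ be multiplication by $N_k$ on $c_k$, and compose kernels using $\mu$. Expanding the holonomy gives
\[
M^N=M\otimes 1+\Phi\mathbf N(1-W\mathbf N)^{-1}\Psi .
\]
Hence $\tau_n=\det(1+A)$ for the finite-rank operator $A=\Psi M^{-1}\Phi\mathbf N(1-W\mathbf N)^{-1}$. Also $(1+A)(1-W\mathbf N)=1+K\mathbf N$, as in the Eynard--Mehta theorem \cite{EM}. The product rule for $\det_2$ gives
\[
{\det}_2(1+K\mathbf N)=\det(1+A)\,{\det}_2(1-W\mathbf N)\,e^{-\tr(\Psi M^{-1}\Phi\mathbf N)} .
\]
The second factor is $1$ because $W$ is strictly time-ordered. The third is $1$ because $\tr N_k=0$.

In the trace expansion of $\log\det_2(1+K\mathbf N)$, every term with two cyclically adjacent equal indices vanishes, since $N_k^2=0$. This proves \eqref{eq:series}, which is also the expansion of $\log\det_2(1+\mathcal K_n)$. Both determinants are entire along each complex line $uN$, so they agree for all $N$.
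\end{proof}

\section{Kernel Asymptotics as $n\to\infty$}\label{sec:ker}

In this section we bound $\mathcal K_n$ and find the limit of $T_n(\mathbf k)$. The conclusion is Theorem~\ref{thm:ker}.

For $p=(x,s)$ define
\[
G_p(z)=(1-s)^{z-x}\prod_{j=0}^{x-1}(z-j),\qquad F(z)=\prod_{j=1}^n(z-\ell_j),\qquad E_p=G_p/F .
\]
The poles of $E_p$ are the $\ell_j\geq x$, and its zeros lie in $[0,x-1]$.

\begin{lemma}\label{lem:kernel}
Let $p=(x,s)$ and $q=(x',s')$. Let $\gd$ surround the poles of $E_p$, and let $\gu$ surround $0,\dots,x'$. Suppose both are simple and positively oriented, and that they meet transversally if at all. Then
\begin{equation}\label{eq:K}
K(p,q)=\frac1{(2\pi\ii)^2}\oint_{\gu}\oint_{\gd}\frac{E_p(z)}{E_q(w)}\,\frac{dz\,dw}{(w-x')(w-z)}+\mathrm{Rem},
\end{equation}
where
\[
\mathrm{Rem}=\frac1{2\pi\ii}\oint_{\gu}\bigl(\mathbf 1_{w\text{ inside }\gd}-\mathbf 1_{s'>s}\bigr)Q(w)\,dw,\qquad Q(w)=\frac{G_p(w)}{G_q(w)(w-x')}.
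\]
\end{lemma}

\begin{proof}
For entire $f$, let $\Lambda(f)=\frac1{2\pi\ii}\oint_{\gu}\frac{f(w)\,dw}{G_q(w)(w-x')}$. Summing residues gives
\[
\Lambda(G_p)=\frac{(s'-s)^{x'-x}}{(x'-x)!}\,\mathbf 1_{x'\geq x}.
\]
So $W(p,q)=\mathbf 1_{s'>s}\Lambda(G_p)$ and $\Phi(i,q)=\Lambda(G_{(i,0)})$. Also $\Psi(p,j)=G_p(\ell_j)/\ell_j!$ and $M_{ij}=G_{(i,0)}(\ell_j)/\ell_j!$.

The functions $G_{(i,0)}$ with $0\le i<n$ are a basis of the polynomials of degree less than $n$. Therefore $(\Psi M^{-1}\Phi)(p,q)=\Lambda(I)$, where $I$ is the polynomial of degree less than $n$ that interpolates $G_p$ at the $\ell_j$. It remains to insert Lagrange's formula in the form
\[
\frac{I(w)}{F(w)}=\frac1{2\pi\ii}\oint_{\gd}\frac{E_p(z)}{w-z}\,dz+\mathbf 1_{w\text{ inside }\gd}\,E_p(w).\qedhere
\]
\end{proof}

We now rescale all contours by $n$ and write $h(z)=\frac1n\log E_p(nz)$. If $(x/n,s)$ converges, then $h'\to S'$ locally uniformly off $[0,\beta]$. Only sites with $x\le\beta n$ matter, since no path from a source to a sink visits the others.

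To each point $p$ of a cut we attach a \emph{base point} $\zeta_n$ and a number $\theta>0$. We then construct contours, symmetric under conjugation and passing through $\zeta_n$, with the following properties. They concern the function $|E_p(nz)/E_p(n\zeta_n)|$ on $\gd$ and its reciprocal on $\gu$.
\begin{enumerate}[label=\textup{(C\arabic*)}]
\item It is at most $1$, and it is $O(e^{-cn})$ outside any fixed neighborhood of $\{\zeta_n,\bar\zeta_n\}$.
\item Its integral with respect to arc length is $O(\theta/\sqrt n)$.
\end{enumerate}
By compactness, all uniform estimates may be proved along convergent sequences of points.

\begin{lemma}[Liquid points]\label{lem:bulk}
Suppose that $(x/n,s)$ tends to a point of $\LL$, and let $\zeta_n$ be the zero of $h'$ that tends to $\zeta$. For every sufficiently large $R$ there are polygonal contours satisfying \textup{(C1)} and \textup{(C2)} with $\theta=1$, such that:
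\begin{itemize}
\item $\gd$ meets $\RR$ only at a point of $(0,\chi)$ and at $R$;
\item $\gu$ meets $\RR$ only at $-R$ and at a point of $(\chi,\beta)$.
\end{itemize}
At $\zeta$, the steepest direction of $\gd$ is that of $\gu$ rotated by $+\pi/2$.
\end{lemma}

\begin{proof}
The function $u=\Re S$ is continuous on $\mathbb C$ and symmetric under conjugation. Its Laplacian is $2\pi(\mathbf 1_{[0,\chi]}\,da-\mathbf m)$. The positive part of this measure is carried by $(0,\chi)$, and the negative part by $(\chi,\beta)$. Around $\zeta$, two \emph{low} sectors, where $u<u(\zeta)$, alternate with two \emph{high} sectors.

Consider the component of $\{u<u(\zeta)\}$ that contains a low sector. If it is bounded, it meets $(0,\chi)$ by the minimum principle. If it is unbounded, it contains all large positive reals, because $S'\to\log(1-s)<0$ at infinity. Similarly, the component of a high sector meets $(\chi,\beta)$ or contains all large negative reals.

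Folding paths into $\HH$, we obtain four polygonal arcs from $\zeta$ to distinct real points, one through each sector. A low arc and a high arc meet only at $\zeta$. Two low arcs cannot meet again in $\HH$, since they would enclose a high sector, contradicting the maximum principle. The same holds for two high arcs.

The four endpoints therefore alternate in type along $\RR$. From left to right, the available zones are the large negative reals (high), $(0,\chi)$ (low), $(\chi,\beta)$ (high), and the large positive reals (low). So each zone is used exactly once. Join the two arcs of each type and reflect them. This gives the contours, and the order of the endpoints gives the claim about directions.

Shift the contours by $o(1)$ near $\zeta$ so that they pass through $\zeta_n$. Properties (C1) and (C2) follow away from $\RR$ from the convergence of $h'$ and from $S''(\zeta)\ne0$. Near the point where $\gd$ meets $(0,\chi)$, the function $E_p$ has zeros but no poles. The required upper bound there follows from upper semicontinuity of logarithmic potentials under weak convergence. The same argument applies to $1/E_p$ near the point where $\gu$ meets $(\chi,\beta)$.
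\end{proof}

\begin{lemma}[The edge and beyond]\label{lem:edge}
Fix a sufficiently small level $s$. There are integers $x_*$ with $x_*/n\to\chi_*$ such that the following holds whenever $x/n$ has a limit in $[\chi_*,\beta]$. There are base points $\zeta_n\to\zeta_*$ and contours satisfying \textup{(C1)} and \textup{(C2)} with
\begin{equation}\label{eq:theta}
\theta^2=\begin{cases}\bigl(n/(x_*-x)\bigr)^{1/2},&x<x_*,\\ n\,(n^{1/3}+x-x_*)^{-2},&x\geq x_*.\end{cases}
\end{equation}
For $x<x_*$, the base point is a zero of $h'$ in $\HH$. The upper halves of $\gd$ and $\gu$ are the spirals
\[
\zeta_ne^{(-1+\ii)v}\quad\text{and}\quad\zeta_ne^{(1+\ii)v},\qquad-\arg\zeta_n\le v\le\pi-\arg\zeta_n .
\]
\end{lemma}

\begin{proof}
Write $z=\zeta_*e^\xi$. For $\chi=\chi_*$ and bounded $\xi$, equations \eqref{eq:SV} and \eqref{eq:edge} give
\[
\frac{dS}{d\xi}=-\frac{2\sigma_0}{\zeta_*}(\cosh\xi-1)\bigl(1+O(1/\zeta_*)\bigr).
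\]
For $\xi=(\mp1+\ii)v$ we have $\Re(\sinh\xi-\xi)=\pm(v-\sinh v\cos v)$. Moreover $v-\sinh v\cos v\geq cv^3$ on $[0,\pi]$. So for small $s$, the function $\Re S-S(\zeta_*)$ is strictly negative on the limiting contour $\gd$ and strictly positive on $\gu$, except at $\zeta_*$. For $x/n\to\chi_*$, this proves (C1) outside a small disc around $\zeta_*$.

For $x/n$ close to $\chi_*$, the function $h'$ has exactly two zeros in that disc, and
\[
\frac{dh}{d\xi}=-g(\xi)(\xi-\xi_1)(\xi-\xi_2).
\]
Here $|g|\asymp1$, and $\arg g$ is as small as we wish. Let $x_*$ be the first $x$ in this range for which the zeros are real. By \eqref{eq:edge} and Hurwitz's theorem, $x_*/n\to\chi_*$.

Suppose $x<x_*$. Take $\xi_1$ with $b=\Im\xi_1>0$ as the base point. Along $\xi=\xi_1+(-1+\ii)v$,
\[
\frac{dh}{dv}=-g\,v\,\bigl(4b+(2+2\ii)v\bigr),
\]
and $4b+2v\geq b+|v|$ for $v\geq-b$. Hence $\Re h$ drops by at least $cv^2(b+|v|)$ from its value at the base point. On $\gu$ it rises by the same amount. The integral in (C2) is thus $O(\min\{n^{-1/3},(nb)^{-1/2}\})$.

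To bound $b$ from below, note that increasing $x$ by one adds $(nz-x)^{-1}\asymp1/n$ to $h'$ on the real diameter of the disc. For $x=x_*-1$, the function $h'$ is negative there. So $b^2\geq c(x_*-1-x)/n$, which gives \eqref{eq:theta}.

For $x=x_*$, take the base point $\xi_0=(\xi_1+\xi_2)/2$ and put $d=(\xi_1-\xi_2)/2\in\RR$. Along $\gd$,
\[
\frac{dh}{dv}=-g\,\bigl((2+2\ii)v^2+(1-\ii)d^2\bigr).
\]
So $\Re h$ drops by at least $cv^3$ on $\gd$, and likewise it rises on $\gu$.

For $x>x_*$ we keep the base point and the contours of $x_*$. Since $\zeta_*$ is large, for $0\le a\le\beta$ we have
\[
|z-a|\le e^{-v/2}|\zeta_n-a|\ \text{ on }\gd,\qquad|z-a|\geq e^{v/2}|\zeta_n-a|\ \text{ on }\gu .
\]
The function in (C1) is therefore at most $\exp(-cnv^3-(x-x_*)v/2)$. This gives (C1) and \eqref{eq:theta}.
\end{proof}

The base points of the two lemmas agree where both are defined. We let $\theta$ be given by \eqref{eq:theta} on the last segment of each cut, and set $\theta=1$ elsewhere. Put $\omega(e)=|E_{e^+}(n\zeta_n)|$.

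Let $e$ and $e'$ lie on different cuts. In \eqref{eq:K} we use the contour $\gd$ of $e^+$ and the contour $\gu$ of $e'^+$. We take $R$ larger than all the spirals, and perturb the polygonal contours so that all intersections are transversal and non-real. The limiting base points of $e$ and $e'$ are distinct.

\begin{lemma}\label{lem:rem}
For crossings on different cuts, $\mathrm{Rem}=O(e^{-cn})\,\omega(e)/\omega(e')$.
\end{lemma}

\begin{proof}
We use the notation of Lemma~\ref{lem:kernel}, in unscaled variables. Suppose first that both contours are spirals. By the choice of the levels $s^{(k)}$, the contour $\gu$ lies inside $\gd$ if $s'>s$, and outside it otherwise. Then $\mathrm{Rem}=0$.

In every other case, the left real point of $\gu$ is outside $\gd$ and its right real point is inside. Each intersection point $w_0$ is far from at least one of the two pairs of base points. So (C1) gives
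\[
Q(w_0)=O(e^{-cn})\,\omega(e)/\omega(e').
\]
There are boundedly many such points. It therefore suffices to write $\mathrm{Rem}$ as a sum of terms of size $O(n|Q(w_0)|)$. Put $\varrho=(1-s)/(1-s')$.

If $x>x'$, then $Q$ is $\varrho^w$ times a polynomial with real zeros. By Cauchy's theorem, $\mathrm{Rem}$ is a signed sum of integrals over the vertical segments $[\bar w_0,w_0]$. On each segment, $|Q|$ is largest at the endpoints.

If $x\le x'$, then $Q$ is a constant times $\varrho^w/\prod_{j=x}^{x'}(w-j)$. Extend each arc of $\gu$ between consecutive intersection points by vertical rays leading away from $\RR$. Each ray integral is $O(n|Q(w_0)|)$. For $x<x'$ this follows from the quadratic decay of $Q$. For $x=x'$ it follows by integration by parts, because $\varrho$ is then bounded away from $1$.

It remains to see that the extended arcs contribute nothing. This is clear for arcs that do not meet $\RR$. The arc through the right real point occurs only when $s'\le s$, that is, when $\varrho\le1$. It can then be closed to the right, where there are no poles. The arc through the left real point occurs only when $\varrho>1$, and it can then be closed to the left.
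\end{proof}

Let $\zeta_k=\zeta(p_k)$. Let $A_k$ be the union of $\zeta(c_k\cap\LL)$, its reflection, and the point $\zeta_*(s^{(k)})$. We orient this arc from $\bar\zeta_k$ to $\zeta_k$. The arcs $A_k$ are disjoint and rectifiable. For reduced $\mathbf k$, define
\begin{equation}\label{eq:T}
T(\mathbf k)=\frac1{(2\pi\ii)^r}\int_{A_{k_1}\times\dots\times A_{k_r}}\prod_{j=1}^r\frac{dz_j}{z_{j+1}-z_j},\qquad z_{r+1}=z_1 .
\end{equation}

\begin{theorem}\label{thm:ker}
After conjugation by a positive function, the operator $\mathcal K_n$ has Hilbert--Schmidt norm at most $C\max_k\|N_k\|$. Moreover $T_n(\mathbf k)\to T(\mathbf k)$ for every reduced $\mathbf k$.
\end{theorem}

\begin{proof}
Let $\bar\mu$ give mass $1/n$ to each site, and let it equal $|ds|$ on vertical segments. Put
\[
\widehat K(e,e')=\frac{\omega(e')}{\omega(e)}\,K(e,e')\,\frac{d\mu}{d\bar\mu}(e').
\]
For a jump we have $E_{e^-}(w)(w-x+1)=(1-s)E_{e^+}(w)$. So for both kinds of crossing, Lemmas~\ref{lem:kernel} and~\ref{lem:rem} give
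\begin{equation}\label{eq:Khat}
\widehat K(e,e')=\frac n{(2\pi\ii)^2}\oint\oint\frac{E_{e^+}(nz)/\omega(e)}{E_{e'^+}(nw)/\omega(e')}\,\frac{\Theta_{e'}(w)}{w-z}\,dz\,dw+O(e^{-cn}).
\end{equation}
Here $\Theta(w)=\dot\chi/(w-\chi)-\dot s/(1-s)$, and $(\dot\chi,\dot s)$ is the unit tangent of the cut.

Where $|w-z|$ is small, one of the two factors is exponentially small by (C1), and $|w-z|^{-1}$ is integrable. Elsewhere (C2) applies. Hence
\[
|\widehat K(e,e')|\le C\,\theta(e)\,\theta(e').
\]
By \eqref{eq:theta}, $\int\theta^2d\bar\mu$ is bounded. This proves the first claim. The part of a last segment with $\chi>\chi_*-\delta$ contributes $O(\delta^{1/2}+n^{-1/3})$ to this integral. So it suffices to find the limit of $T_n$ when the cuts are truncated to compact subsets of $\LL$, and then let $\delta\to0$.

On truncated cuts, the saddle-point method applied to \eqref{eq:Khat} gives, uniformly,
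\[
\widehat K(e,e')=\sum_{\varepsilon,\varepsilon'\in\{+,-\}}\frac{a_\varepsilon(e)\,b_{\varepsilon'}(e')}{\zeta_{\varepsilon'}(e')-\zeta_\varepsilon(e)}+o(1).
\]
The subscript $-$ denotes the complex conjugate of the quantity with subscript $+$, and
\[
\zeta_+=\zeta,\qquad a_+=\frac{e^{\ii\vartheta}\,e^{\ii\phi^\downarrow}}{\ii\sqrt{2\pi|S''(\zeta)|}},\qquad b_+=\frac{e^{-\ii\vartheta}\,e^{\ii\phi^\uparrow}\,\Theta(\zeta)}{\ii\sqrt{2\pi|S''(\zeta)|}} .
\]
Here $\vartheta=\arg E_{e^+}(n\zeta_n)$, and $\phi^\downarrow,\phi^\uparrow$ are the steepest directions of the two contours.

By Lemma~\ref{lem:bulk}, $e^{\ii(\phi^\downarrow+\phi^\uparrow)}=\ii|S''|/S''$. Differentiating $S'(\zeta)=0$ along the cut gives $\Theta(\zeta)=-S''(\zeta)\dot\zeta$. Thus
\[
a_+b_+=-\frac{\dot\zeta}{2\pi\ii},\qquad a_-b_-=\frac{\dot{\bar\zeta}}{2\pi\ii}.
\]
Together these two terms are the measure $dz/(2\pi\ii)$ on $A_k$.

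The mixed products $a_\pm b_\mp$ contain the factor $e^{\pm2\ii\vartheta}$, which tends weakly to zero. Indeed, $\zeta_n$ is a critical point of $h$. So along a horizontal segment, $\vartheta$ increases by $\arg(\zeta-\chi)+o(1)$ per site, and $\arg(\zeta-\chi)\in(0,\pi)$. Along a vertical segment, $\partial_s\vartheta=-n\Im\zeta_n/(1-s)$. Expanding the cyclic product now gives \eqref{eq:T}.
\end{proof}

\section{Double-dimer loops, $\CLE$ and the Gaussian free field}\label{sec:cle}

In this section we prove the main results, Theorems~\ref{thm:lam} and~\ref{thm:regions}. Let
\[
G(z,w)=\frac1{2\pi}\log\Bigl|\frac{z-\bar w}{z-w}\Bigr|,
\]
and let $\Xi$ be the GFF on $\HH$ with covariance $G$.

For a lamination $\Lambda$, put $f_\Lambda(N)=\prod_{\gamma\in\Lambda}\frac12\tr\mathrm{hol}(\gamma)$. The \emph{complexity} $|\Lambda|$ is the least number of times $\Lambda$ crosses a fixed triangulation of the punctured domain. Call a family $(c_\Lambda)$ \emph{rapidly decreasing} if $c_\Lambda=O(R^{-|\Lambda|})$ for every $R$. Let $P(\Lambda)$ be the probability that the nested $\CLE$ has lamination $\Lambda$ relative to $\zeta_1,\dots,\zeta_m$. We quote the following results.

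\begin{theorem}\label{thm:known}\leavevmode
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item \textup{(Bai--Wan \cite{BW}.)} The family $P(\Lambda)$ is rapidly decreasing. In particular, $\tau(N)=\sum_\Lambda P(\Lambda)f_\Lambda(N)$ is entire on the set of nilpotent $m$-tuples.

\item \textup{(Dub\'edat \cite{Dub}.)} For small nilpotent $N$, the function $\tau(N)$ is the Jimbo--Miwa--Ueno tau function \cite{JMU} of the Fuchsian system
\[
Y'=\sum_\nu\frac{B_\nu}{z-\nu}\,Y,\qquad\nu\in\{\zeta_k,\bar\zeta_k\}_{k=1}^m .
\]
Here the residues are small and nilpotent, $\infty$ is a regular point, and the monodromy is the given representation on $\HH$ and its mirror image on $-\HH$. That is, under isomonodromic motion of the punctures,
\begin{equation}\label{eq:JMU}
d\log\tau=\sum_{\{\nu,\nu'\}}\tr(B_\nu B_{\nu'})\,d\log(\nu-\nu'),
\end{equation}
and $\tau\to1$ as the punctures tend to distinct boundary points.

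\item \textup{(Basok--Chelkak \cite{BC}.)} For each $\Lambda_0$ there are a constant $C$ and a compact set $\mathcal C$ of nilpotent $m$-tuples such that
\[
|c_{\Lambda_0}|\le C\sup_{\mathcal C}\Bigl|\sum_\Lambda c_\Lambda f_\Lambda\Bigr|
\]
for every rapidly decreasing family $(c_\Lambda)$.

\item \textup{(Miller--Sheffield; see \cite{ASW}.)} Give the loops of the nested $\CLE$ independent uniform signs $\xi_\gamma$. Then $\sqrt{\pi/2}\,\sum_\gamma\xi_\gamma\mathbf 1_{\mathrm{int}\,\gamma}$ has the law of $\Xi$. In particular, the expected number of loops surrounding both $z$ and $w$ is $\frac2\pi G(z,w)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:lam}
Suppose Assumption~\ref{ass} holds. Let $p_1,\dots,p_m\in\LL$ be distinct, and let $p^n_k\to p_k$ be marked points. Let $P_n(\Lambda)$ be the probability that $\Gamma_n$ has lamination $\Lambda$ relative to $p_1^n,\dots,p_m^n$. Then
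\[
\sum_\Lambda|P_n(\Lambda)-P(\Lambda)|\longrightarrow0,
\]
where $P$ is the law of the lamination of the nested $\CLE$ in $\HH$ relative to $\zeta(p_1),\dots,\zeta(p_m)$.
\end{theorem}

\begin{proof}
The function $\det_2(1+\mathcal K_n)$ is entire in the entries of $N$. By Theorem~\ref{thm:ker} and the inequality $|\det_2(1+\mathcal K)|\le\exp(\frac12\|\mathcal K\|_{\mathrm{HS}}^2)$, these functions are locally bounded, uniformly in $n$. Their Taylor coefficients converge, by the same theorem.

So $\tau_n$ converges locally uniformly to an entire function $\mathcal F$. For small $N$, $\log\mathcal F$ is the series \eqref{eq:series} with $T$ in place of $T_n$. By Lemma~\ref{lem:tau} and Theorem~\ref{thm:known}(b), $\mathcal F=\tau$ for small nilpotent $N$. By part (a), both sides are entire along each line $uN$, so they agree for all nilpotent $N$.

Thus $\sum_\Lambda(P_n(\Lambda)-P(\Lambda))f_\Lambda\to0$ uniformly on compact sets. Each $P_n$ has finite support, so part (c) gives $P_n(\Lambda)\to P(\Lambda)$ for every $\Lambda$. Scheff\'e's lemma completes the proof.
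\end{proof}

We next pass from homotopy classes to regions. Assume that $\max_k\mathsf x_k\to0$. For $u\in\RR\times(0,1)$, let $[u]$ be a nearest marked point, and let $H_n(u)$ be the number of paths to the left of $[u]$. For $\gamma\in\Gamma_n$, let $D_\gamma$ be the set of $u$ such that $\gamma$ surrounds $[u]$. For two independent samples,
\begin{equation}\label{eq:signs}
H_n-H_n'=\sum_{\gamma\in\Gamma_n}\xi_\gamma\mathbf 1_{D_\gamma}.
\end{equation}
Given the loops, the signs $\xi_\gamma$ are independent and uniform, because the two covers may be exchanged along any loop.

Let $D_1,D_2,\ldots\subset\LL$ be the preimages under $\zeta$ of the interiors of the $\CLE$ loops, listed by decreasing area. We write $|D|$ for the area of $D$ in the $(\chi,s)$-plane.

\begin{lemma}\label{lem:mass}
We have $\displaystyle\lim_{n\to\infty}\EE\sum_{\gamma\in\Gamma_n}|D_\gamma|^2=\frac{\sigma_0}6=\EE\sum_j|D_j|^2$.
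\end{lemma}

\begin{proof}
By \eqref{eq:signs}, the first expectation equals $2\operatorname{Var}\int H_n$, with the integral taken over the rectangle. The partition function is a constant times $(\sum_k\mathsf x_k)^{|\lambda|}$, by the transfer matrices of Lemma~\ref{lem:LGV}. So the numbers of cells in the layers are multinomial, with $|\lambda|$ trials and probabilities $\mathsf x_k$.

A cell that lies at level $s$ contributes $-(1-s)/n$ to $\int H_n$, up to the mesh size. Since $|\lambda|/n^2\to\sigma_0$, we get $\operatorname{Var}\int H_n\to\sigma_0/12$.

For the second equality, consider on $\HH$ the function
\[
v_s(z)=s\,\Im z-(\Im V_s(z))_+=\Im z\,\min\{s,(1-s)\mathfrak q(z)\}.
\]
It is nonnegative and superharmonic. Its Riesz measure is $|V_s'|\,|dz|=d\chi$ on the image of level $s$. A nonnegative harmonic minorant is at most $s\,\Im z$, so it is a multiple of $\Im z$. It vanishes because $\mathfrak q\to0$ at infinity. Therefore
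\[
v_s(z)=\int G(z,\zeta(\chi,s))\,d\chi .
\]
Letting $z\to\ii\infty$ gives $\int\Im\zeta(\chi,s)\,d\chi=\pi(1-s)\sigma_0$. For $s\le s'$, the function $v_{s'}$ equals $\Im z\,(1-s')s/(1-s)$ on the image of level $s$. Hence
\[
\iint G\bigl(\zeta(\chi,s),\zeta(\chi',s')\bigr)\,d\chi\,d\chi'=\pi\sigma_0\,s(1-s').
\]
Integrate over $s$ and $s'$, and apply Theorem~\ref{thm:known}(d).
\end{proof}

\begin{theorem}\label{thm:regions}
Suppose that Assumption~\ref{ass} holds and $\max_k\mathsf x_k\to0$. The pair of tableaux can be coupled with the signed nested $\CLE$ so that the following hold.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item The sets $D_\gamma$, $\gamma\in\Gamma_n$, padded by empty sets, can be listed as $D_1^n,D_2^n,\dots$ with
\[
\EE\sum_j|D_j^n\,\triangle\,D_j|^2\longrightarrow0 .
\]
\item Let $\Xi$ be the GFF built from the signed loops in Theorem~\ref{thm:known}\textup{(d)}. For every bounded measurable $f$,
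\[
\sqrt{\pi/2}\int f\,(H_n-H_n')\,du\longrightarrow\Xi\bigl(\zeta_*(f\mathbf 1_\LL\,du)\bigr)\quad\text{in }L^2,
\]
where $\zeta_*(\cdot)$ denotes the pushforward under $\zeta$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $\eta>0$, and choose $J$ with $\EE\sum_{j>J}|D_j|^2<\eta$. Fix $\delta>0$, and let $U_1,U_2,\dots$ be independent uniform points of $\LL$.

Choose a finite partition $\mathcal Q$ of $\LL$ and an integer $m_0$ with the following property. With probability at least $1-\delta$, each of $D_1,\dots,D_J$ contains two of $U_1,\dots,U_{m_0}$, and differs from a union of cells of $\mathcal Q$ by area at most $\delta$.

Call a region \emph{large} if it contains two of $U_1,\dots,U_{m_0}$. By Theorem~\ref{thm:lam}, the number of large regions of $\Gamma_n$ is tight. We can therefore choose $m>m_0$, independent of $n$, so that the following holds with probability at least $1-\delta$ in each ensemble. For every large region $D$ and every $B\in\mathcal Q$, the empirical estimate of $|D\cap B|$ from $U_{m_0+1},\dots,U_m$ is accurate to within $\delta/\#\mathcal Q$.

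Now apply Theorem~\ref{thm:lam} conditionally on $U_1,\dots,U_m$. It couples the two ensembles so that their laminations agree with probability $1-o(1)$. When they agree, $D_1,\dots,D_J$ are matched with regions $D_1^n,\dots,D_J^n$ of distinct loops, and matched regions contain the same sample points.

Outside an event of probability $3\delta+o(1)$, we then have
\[
\sum_{B\in\mathcal Q}\bigl||D_j^n\cap B|-|D_j\cap B|\bigr|\le2\delta\qquad(j\le J).
\]
Since $D_j$ is within $\delta$ of a union of cells, this gives $|(D^n_j\cap\LL)\triangle D_j|\le4\delta$. On the exceptional event, take $D_1^n,\dots,D_J^n$ to be empty. List all remaining regions after these.

All areas are bounded, so
\[
\EE\sum_{j\le J}|D_j^n\cap\LL|^2\geq\frac{\sigma_0}6-\eta-CJ\delta-o(1).
\]
Comparing with Lemma~\ref{lem:mass}, we obtain
\[
\EE\Bigl[\sum_{j\le J}|D_j^n\setminus\LL|^2+\sum_{j>J}|D_j^n|^2\Bigr]\le\eta+CJ\delta+o(1).
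\]
Hence $\EE\sum_j|D_j^n\triangle D_j|^2\le C(\eta+J\delta)+o(1)$. A diagonal argument proves (a).

For (b), give $D_j^n$ and $D_j$ the same sign. By \eqref{eq:signs}, the mean square of the difference between the two sides is at most $\frac\pi2\|f\|_\infty^2\,\EE\sum_j|D_j^n\triangle D_j|^2$.
\end{proof}

\appendix
\section{Technical Results}\label{app:tau}

The link between Cauchy-kernel determinants and tau functions is classical \cite{Pal,IIKS}. We include a proof of the version we need, to fix all normalizations.

\begin{lemma}\label{lem:tau}
For small nilpotent $N$, define $\log\mathcal F$ by the series \eqref{eq:series} with $T$ in place of $T_n$. Then $\mathcal F$ is the tau function described in Theorem~\ref{thm:known}\textup{(b)}.
\end{lemma}

\begin{proof}
Write $\sum\!\int$ for the operation
\[
\sum_{r\geq1}(-1)^r\sum_{k_j\ne k_{j+1}}N_{k_1}\cdots N_{k_r}\int_{A_{k_1}\times\dots\times A_{k_r}}\frac{dz_1\cdots dz_r}{(2\pi\ii)^r\prod_{j<r}(z_{j+1}-z_j)}\,(\,\cdot\,).
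\]
For $z$ and $w$ off the arcs, put
\[
Y(z)=1+\sum\!\!\int\frac1{z-z_r},\quad\widetilde Y(w)=1+\sum\!\!\int\frac1{z_1-w},\quad Z(w,z)=\sum\!\!\int\frac1{(z_1-w)(z-z_r)} .
\]
These series converge for small $N$. Use the identity $z-w=(z_1-w)+(z_2-z_1)+\dots+(z-z_r)$ together with $N_k^2=0$. This gives
\[
\widetilde Y(w)Y(z)=1+(z-w)Z(w,z).
\]
Hence $\widetilde Y=Y^{-1}$ and $Z(z,z)=Y^{-1}Y'$.

The function $YN_k$ is analytic near $A_k$. Moreover,
\[
Y(z)-\frac1{2\pi\ii}\int_{A_k}\frac{Y(w)N_k}{w-z}\,dw
\]
is analytic there as well. So $Y_{\mathrm{left}}=Y_{\mathrm{right}}(1+N_k)$ across $A_k$. Near an endpoint $\nu$ of $A_k$,
\[
Y(z)=Y_\nu(z)\,(z-\nu)^{\pm N_k/2\pi\ii},
\]
with $Y_\nu$ analytic. The sign is $+$ at $\zeta_k$ and $-$ at $\bar\zeta_k$.

By Liouville's theorem, $\det Y=1$ and $Y'Y^{-1}=\sum_\nu B_\nu/(z-\nu)$. Here $B_\nu=B_\nu(\nu)$, where
\[
B_\nu(z)=\pm\frac1{2\pi\ii}\,YN_kY^{-1}=\pm\frac1{2\pi\ii}\,Y_\nu N_kY_\nu^{-1}.
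\]
Crossing the last segment of $c_k$ in the direction of increasing $s$ means crossing $A_k$ from right to left. So continuation along a loop $\gamma$ in $\HH$, or along its reflection, multiplies $Y$ on the right by $\mathrm{hol}(\gamma)^{-1}$. Thus $Y$ has the required monodromy, which does not change when the endpoints move.

By Cauchy's theorem, $\mathcal F$ is analytic in the $2m$ endpoints. Differentiating its series term by term gives
\[
\partial_\nu\log\mathcal F=\pm\frac1{2\pi\ii}\lim_{z\to\nu}\tr\bigl(N_kZ(z,z)\bigr)=\lim_{z\to\nu}\sum_{\nu'}\frac{\tr(B_\nu(z)B_{\nu'})}{z-\nu'} .
\]
Since $\tr B_\nu(z)^2\equiv0$, we have $\tr(B_\nu(z)B_\nu)=O((z-\nu)^2)$. So the term $\nu'=\nu$ drops out, and we obtain \eqref{eq:JMU}. Finally, $\mathcal F\to1$ when the arcs shrink to distinct real points.
\end{proof}

\section{Lozenge Tilings of the Hexagon}\label{app:hex}

Consider the hexagon with sides $n,b_n,c_n$, where $b_n/n\to b>0$ and $c_n/n\to c>0$. Put $t=b_n+c_n$. Its tilings are systems of $n$ non-intersecting paths with $t$ steps in $\{0,1\}$, running from $\{0,\dots,n-1\}$ to $\{b_n,\dots,b_n+n-1\}$. The associated dimer graph is a piece of the honeycomb lattice.

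We use the coordinates $\chi=x/n$ and $s=\kappa/t$, where $\kappa$ is the number of steps taken. The marked points are $((x-\frac12)/n,\kappa/t)$. Set
\[
X(s)=\frac{b(1+b+c)}{b+c}\,s,\qquad X'(s)=\frac c{b+c}\,(1-s),\qquad r(s)=\sqrt{\frac{1-s}s}.
\]
The liquid region $\LL$ is the interior of the inscribed ellipse. It is parametrized by
\[
\chi=X+X'+2\sqrt{XX'}\cos\phi,\qquad0<\phi<\pi,\quad0<s<1 .
\]
Its spectral coordinate is $\zeta=r(s)e^{\ii\phi}$; compare \cite{Dui}.

\begin{theorem}\label{thm:hex}
For two independent uniformly random tilings of the hexagon, the conclusion of Theorem~\ref{thm:lam} holds whenever $p_1,\dots,p_m$ have distinct $s$-coordinates. The conclusions of Theorem~\ref{thm:regions} also hold.
\end{theorem}

\begin{proof}
We take horizontal cuts running to the right from the punctures. The first part of Lemma~\ref{lem:LGV} and Proposition~\ref{prop:fred} apply with the same proofs. So for the first claim, we need only prove the conclusion of Theorem~\ref{thm:ker}, with $A_k=\{r(s_k)e^{\ii\phi}:|\phi|\le\phi_k\}$. Here $(s_k,\phi_k)$ are the coordinates of $p_k$.

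We recall the Hahn structure of the paths \cite{Joh,Gor}. Put
\[
u_\kappa(x)=\frac1{x!\,(\kappa+n-1-x)!},\qquad v_\kappa(x)=\frac1{(b_n+n-1-x)!\,(c_n-\kappa+x)!}.
\]
The support of $u_\kappa v_\kappa$ is the set of positions available at level $\kappa$. One forward step maps $u_\kappa f$ to
\[
u_{\kappa+1}(x)\,\bigl[(\kappa+n-x)f(x)+xf(x-1)\bigr].
\]
One backward step maps $v_{\kappa+1}g$ to
\[
v_\kappa(x)\,\bigl[(c_n-\kappa+x)g(x)+(b_n+n-1-x)g(x+1)\bigr].
\]
The two maps on polynomials are adjoint, and neither raises degrees. In degree $j$ they multiply leading coefficients by $\kappa+n-j$ and $t-\kappa+n-1-j$, respectively.

Let $\varphi_j^\kappa$ be the orthonormal polynomials for the weight $u_\kappa v_\kappa$, multiplied by $\sqrt{u_\kappa v_\kappa}$. It follows that, up to diagonal conjugation, the one-step transfer matrix is
\[
\sum_jd_j^\kappa\,\varphi_j^\kappa(x)\,\varphi_j^{\kappa+1}(x'),\qquad d_j^\kappa=\sqrt{(\kappa+n-j)(t-\kappa+n-1-j)}.
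\]
The sum runs over the indices $j$ present at both levels. At levels $0$ and $t$, these are $0,\dots,n-1$.

For $\kappa<\kappa'$, let $d_j=\prod_{\kappa\le i<\kappa'}d^i_j$, with $d_j=0$ if the index $j$ is absent at one of these levels. In the bases $\varphi_j$, the kernel $K$ is diagonal. From level $\kappa$ to level $\kappa'$ its entries are $-d_j\mathbf 1_{j\geq n}$. From level $\kappa'$ to level $\kappa$ they are $d_j^{-1}\mathbf 1_{j<n}$.

Conjugate by the scalars $\prod_{i<\kappa}d_n^i$, and index the basis by $l=j-n\in\mathbb Z$. Consider the block from a level near $s$ to a level near $s'\ne s$. By the formula for $d_j^\kappa$, its entries are $O(e^{-c'|l|})$ for some $c'>0$. They converge to
\[
-\Bigl(\frac{r(s')}{r(s)}\Bigr)^l\mathbf 1_{l\geq0}\quad\text{if }s<s',\qquad\Bigl(\frac{r(s')}{r(s)}\Bigr)^l\mathbf 1_{l<0}\quad\text{if }s>s' .
\]
So the blocks converge in trace norm. After Fourier transformation, both limits have kernel $z/(w-z)$, where $z=r(s)e^{\ii\phi}$ and $w=r(s')e^{\ii\phi'}$, with respect to the measure $d\phi/2\pi=dz/(2\pi\ii z)$.

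In the same basis, restriction to a cut is a spectral projection of the Jacobi matrix of $u_\kappa v_\kappa$. This weight is the Hahn weight with parameters $(-b_n-n,\,-c_n-n,\,\kappa+n-1)$. By the explicit recurrence \cite[Section~9.5]{KLS}, for fixed $l$ the diagonal and off-diagonal entries, divided by $n$, tend to $X+X'$ and $\sqrt{XX'}$.

The rescaled Jacobi matrices are uniformly bounded. So they converge strongly to multiplication by $X+X'+2\sqrt{XX'}\cos\phi$, which has no eigenvalues. The spectral projections therefore converge strongly to multiplication by $\mathbf 1_{|\phi|\le\phi_k}$. Together with the trace-norm convergence of the blocks, this gives the Hilbert--Schmidt bound and $T_n(\mathbf k)\to T(\mathbf k)$. The proof of Theorem~\ref{thm:lam} now applies.

For the second claim, the sample points in the proof of Theorem~\ref{thm:regions} almost surely have distinct levels. So it only remains to check that the first and last quantities in Lemma~\ref{lem:mass} agree.

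Let $\kappa<\kappa'$, and let $\mathsf a_\kappa$ be the entry $(n-1,n)$ of the Jacobi matrix at level $\kappa$. By the determinantal formula for correlations, the sums of the path positions at the two levels have covariance $\mathsf a_\kappa\mathsf a_{\kappa'}\,d_n/d_{n-1}=O(n^2)$. Thus the covariance of $\int H_n\,d\chi$ at levels $s<s'$ converges boundedly to
\[
\sqrt{X(s)X'(s)X(s')X'(s')}\;\frac{r(s')}{r(s)} .
\]
On the other hand, on these two levels,
\[
G=\frac1\pi\sum_{l\geq1}\frac1l\Bigl(\frac{r(s')}{r(s)}\Bigr)^l\sin l\phi\,\sin l\phi',\qquad|d\chi|=2\sqrt{XX'}\,\sin\phi\,d\phi .
\]
Only the term $l=1$ contributes to $\frac1\pi\iint G\,d\chi\,d\chi'$, and it gives the same value. Integrating over $s$ and $s'$ completes the proof.
\end{proof}

\end{document}
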